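\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title[Superlinear lower bounds for resonances]{Superlinear lower bounds for resonances in logarithmic neighborhoods of the real axis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every non-elementary convex cocompact hyperbolic manifold has a superlinear number of resonances in each logarithmic neighborhood of the real axis. The same holds for the Neumann Laplacian outside any three or more strictly convex obstacles without eclipse, and for every analytic contact Anosov flow. These results follow from a rigidity theorem: if the linear lower bound of Sj\"ostrand and Zworski has the correct order, then the dynamical Dirichlet series is a quotient of two exponential polynomials.
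\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

In 1982, Bardos, Guillot, and Ralston \cite{BGR} showed that the ray trapped between two strictly convex obstacles produces infinitely many scattering resonances in every logarithmic neighborhood of the real axis. One would like to know how many resonances a trapped set must produce there. For $\rho>0$, let $N_\rho(T)$ be the number of resonances $\lambda$ such that
\[
1\le \Re\lambda\le T,\qquad \Im\lambda\ge-\rho\log\Re\lambda .
\]
Sj\"ostrand and Zworski \cite{SZ93} proved that one non-degenerate closed trajectory, whose singularity in the wave trace is not cancelled, forces
\begin{equation}\label{eqn:SZ}
N_\rho(T)\gg T
\end{equation}
once $\rho$ is large enough in terms of its length.

For two obstacles, \eqref{eqn:SZ} is not the true order. Ikawa \cite{Ik83} and G\'erard \cite{Gerard} located the resonances in every horizontal strip, and their description gives $N_\rho(T)/T\to\infty$. When the trapped set is chaotic, no such description is available, although one expects many more resonances. If the trapped set in the unit cotangent bundle has dimension $1+2\delta$, then the fractal Weyl law \cite{LSZ} predicts about $T^{1+\delta}$ resonances up to frequency $T$ in a sufficiently wide strip. Upper bounds of this shape originate with Sj\"ostrand \cite{Sj}; see \cite{GLZ,NSZ}, and Soares \cite{Soares} for a recent refinement. The general lower bounds are much smaller:
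\begin{itemize}
\item For hyperbolic surfaces of infinite area, Guillop\'e and Zworski \cite{GZ99} found $\Omega(T^{1-\epsilon})$ resonances in a strip whose width depends on $\epsilon$. Schenck \cite{Schenck} obtained related bounds in variable curvature. When $\delta>\frac12$, Jakobson and Naud \cite{JN} found a sequence of unit discs, in any logarithmic neighborhood, that contain unboundedly many resonances.
\item For several convex obstacles, the bounds in strips are also sublinear; see Petkov \cite{Petkov}.
\item For Anosov flows, Jin and Zworski \cite{JZ} and Jin and Tao \cite{JT} proved sublinear bounds in strips. For contact flows, Faure and Tsujii \cite{FT} proved a Weyl law for a band of resonances, provided that the band is isolated from the others.
\end{itemize}

These results leave open whether \eqref{eqn:SZ} can be the true order for a non-elementary hyperbolic surface, or for three convex obstacles. The difficulty is not only technical. A finite metric graph with leads can have exponentially many closed orbits and a mixing flow on its trapped set, yet its resonances are zeros of an exponential polynomial, and so their number is $O(T)$.

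We answer this question for hyperbolic manifolds and for the Neumann problem, with no genericity, arithmeticity, or pinching hypothesis. The result is local in the frequency and ignores multiplicities. Let $n(T,r)$ be the number of \emph{distinct} resonances in the disc $|\lambda-T|\le r$.

\begin{thm}\label{thm:main}
Consider the resonances of any one of the following.
\begin{enumerate}[(a)]
\item The Laplacian on a non-elementary orientable hyperbolic manifold $\Gamma\backslash\mathbb{H}^d$ of infinite volume, which is either convex cocompact or a geometrically finite surface.
\item The Neumann Laplacian on $\R^d\setminus(\cO_1\cup\dots\cup\cO_J)$, where $d\ge2$ and $J\ge3$. Here the $\cO_j$ are disjoint compact convex bodies with smooth boundaries of positive curvature, and none of them meets the convex hull of two others.
\item A real-analytic contact Anosov flow on a closed manifold.
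\end{enumerate}
Then for every $\rho>0$,
\begin{equation}\label{eqn:main}
\lim_{T\to\infty}\frac{n(T,\rho\log T)}{\log T}=\infty
\qquad\text{and}\qquad
\lim_{T\to\infty}\frac{N_\rho(T)}{T}=\infty .
\end{equation}
In case (b), the same holds for the Dirichlet Laplacian if only finitely many lengths are shared by two periodic rays whose numbers of reflections have opposite parity.
\end{thm}

\begin{remarks}$ $
\begin{itemize}
\item Case (a) includes surfaces with arbitrarily small $\delta>0$. Case (b) includes three discs in the plane. Case (c) includes the geodesic flow of every closed analytic manifold of negative curvature.
\item The condition for the Dirichlet problem holds for generic obstacles \cite{PS}. We do not know how to remove it.
\item Theorem \ref{thm:main} falls well short of the fractal Weyl law. The proof uses compactness and gives no rate in \eqref{eqn:main}. It also gives no new bound in a strip of fixed width.
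\end{itemize}
\end{remarks}

We deduce Theorem \ref{thm:main} from a statement about trace formulas in general. Write $\widehat\phi(z)=\int\phi(t)e^{-izt}\,dt$. Let $\cR$ be a multiset of complex numbers, which we continue to call resonances, with the following two properties.
\begin{enumerate}[(A)]
\item There are $C_0,D\ge0$ such that $\Im\lambda\le C_0$ for all $\lambda\in\cR$, and $\#\{\lambda\in\cR:|\lambda|\le r\}\ll r^D$ for $r\ge1$.
\item There are a set $\cL\subset(0,\infty)$ with finitely many elements in each bounded interval, nonzero complex numbers $(a_\ell)_{\ell\in\cL}$, and a function $w\in L^1_{\mathrm{loc}}(0,\infty)$ such that
\begin{equation}\label{eqn:trace}
\sum_{\lambda\in\cR}\widehat\phi(\lambda)=\sum_{\ell\in\cL}a_\ell\,\phi(\ell)+\int_0^\infty w(t)\phi(t)\,dt
\qquad\text{for all }\phi\in C_c^\infty(0,\infty).
\end{equation}
\end{enumerate}
By an exponential polynomial, we mean a finite sum $\sum_x c_xe^{-sx}$ with $x\in\R$ and $c_x\in\CC$.

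\begin{thm}\label{thm:rigidity}
Suppose that $\cR$ satisfies (A) and (B), and that for some $\rho>0$,
\begin{equation}\label{eqn:few}
\liminf_{T\to\infty}\frac{n(T,\rho\log T)}{\log T}<\infty .
\end{equation}
Then the following hold.
\begin{enumerate}[(i)]
\item There are exponential polynomials $P\not\equiv0$ and $Q$ such that, as formal Dirichlet series,
\[
P(s)\sum_{\ell\in\cL}a_\ell e^{-s\ell}=Q(s).
\]
\item There are a finite set $\cL_0\subset\cL$ and numbers $\omega_1,\dots,\omega_r>0$ such that
\[
\cL\subset\cL_0+\Z_{\ge0}\,\omega_1+\dots+\Z_{\ge0}\,\omega_r .
\]
In particular, $\#\{\ell\in\cL:\ell\le x\}\ll x^r$ for $x\ge1$.
\end{enumerate}
\end{thm}

\begin{remarks}$ $
\begin{itemize}
\item Metric graphs satisfy \eqref{eqn:few}, and their dynamical series have the form in (i). Thus the length data of any system with linearly many resonances must resemble those of a graph.
\item The closest results of this kind concern Fourier quasicrystals. Olevskii and Ulanovskii \cite{OU} proved that a Fourier quasicrystal on the line with unit masses is the zero set of an exponential polynomial; for recent extensions, see Wei \cite{Wei} and Alon and Kummer \cite{AK}. In that setting the points are real and their density is finite everywhere. Here they are complex and may number $r^D$, and \eqref{eqn:few} restricts them only in an arbitrarily sparse sequence of discs.
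\end{itemize}
\end{remarks}

The proof of \eqref{eqn:SZ} tests the trace formula near a single length. We test it instead against functions whose Fourier transforms vanish at all the resonances in a disc. Under \eqref{eqn:few}, a dimension count in the style of Landau \cite{Landau} and Nitzan and Olevskii \cite{NO} supplies many such functions on an interval of fixed length. A kernel raised to a power of size $\log T$ suppresses the resonances outside the disc. Averaging over the frequency and applying a mean value inequality, we obtain a linear recurrence for the $a_\ell$ with square-summable coefficients. We then replace it by a recurrence with finitely many terms. This last step adapts the boundary-counting argument of Delyon and Souillard \cite{DS} and Elek \cite{Elek}.

Section \ref{sec:aux} records the trace formulas and two elementary estimates. In Section \ref{sec:rigidity}, we reduce Theorem \ref{thm:rigidity} to two propositions, which are proved in Sections \ref{sec:annihilate} and \ref{sec:finite}. In Section \ref{sec:lengths}, we show that the conclusion of Theorem \ref{thm:rigidity} fails for each system in Theorem \ref{thm:main}.

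\section{Auxiliary Results}\label{sec:aux}

\subsection{Notation}
We adopt the following conventions.
\begin{itemize}
\item Sums over $\cR$, and the count in (A), include multiplicities. The set $\cL$ has no multiplicities.
\item Closed geodesics, periodic rays, and closed orbits need not be primitive. Such an orbit $\gamma$ has length $\ell_\gamma$, primitive length $\ell_\gamma^\#$, and linearized Poincar\'e map $\mathcal P_\gamma$.
\item For $E\subset\R$, we write $l^2(E)$ for the Hilbert space of functions $v:E\to\CC$ with $\sum_{y\in E}|v(y)|^2<\infty$, and we set $\supp v=\{y:v(y)\ne0\}$. The space $L^2(E)$ is formed with Lebesgue measure. Functions in either space are extended by zero to $\R$.
\item Implied constants may depend on the system, on $\rho$, and on fixed test functions. They never depend on the frequencies $T$ and $\xi$.
\end{itemize}

\subsection{Trace formulas}
In case (a) of Theorem \ref{thm:main}, we write the spectral parameter as $\frac{d-1}{2}-i\lambda$. In case (b) with $d$ even, $\cR$ consists of the resonances in a fixed small sector below the positive real axis, together with their images under $\lambda\mapsto-\bar\lambda$. In case (c), $\cR$ consists of the Pollicott--Ruelle resonances, normalized to lie in $\Im\lambda\le0$. The next lemma collects known results.

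\begin{lem}\label{lem:trace}
Each system in Theorem \ref{thm:main} satisfies (A) and (B), with the following data.
\begin{enumerate}[(a)]
\item The set $\cL$ consists of the lengths of all closed geodesics, and $a_\ell>0$.
\item We have
\[
a_\ell=\sum_{\ell_\gamma=\ell}\frac{\varepsilon_\gamma\,\ell_\gamma^\#}{|\det(I-\mathcal P_\gamma)|^{1/2}},
\]
where $\gamma$ runs over oriented periodic rays, and $\cL=\{\ell:a_\ell\ne0\}$. For the Neumann problem $\varepsilon_\gamma=1$. For the Dirichlet problem $\varepsilon_\gamma=(-1)^k$ if $\gamma$ has $k$ reflections.
\item We have $a_\ell=\sum_{\ell_\gamma=\ell}\ell_\gamma^\#\,|\det(I-\mathcal P_\gamma)|^{-1}$. The series $\sum_\ell a_\ell e^{-s\ell}$ converges absolutely for large $\Re s$. It is the logarithmic derivative of an entire function whose zeros are the points $s=-i\lambda$ with $\lambda\in\cR$.
\end{enumerate}
\end{lem}

\begin{proof}
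For surfaces, (A) is in \cite{GZ95} and (B) is in \cite{GZ97,GZ99}. For convex cocompact manifolds, see \cite{Borthwick} and \cite{GN}, respectively. In both settings, the terms that do not come from closed geodesics are smooth for $t>0$.

For obstacles, (A) is in \cite{SZ91,Vodev1,Vodev2}. The Poisson formula identifies $\sum_{\lambda}e^{-i\lambda t}$ with the wave trace for $t>0$. It is exact in odd dimensions \cite{Melrose,SZ94}, and it holds up to a smooth function in even dimensions \cite{Zworski}. Under our hypotheses, all periodic rays are transversal and non-degenerate. The wave trace then equals $\sum_\ell a_\ell\delta_\ell$ modulo $L^1_{\mathrm{loc}}(0,\infty)$; see \cite{GM,PS} and the introduction of \cite{CP}.

For analytic Anosov flows, (A) is in \cite{GBJ}, and (B) holds with $w=0$ by \cite{Jezequel}. For the entire function, see \cite{DZ,GBJ}.
\end{proof}

\subsection{A weight function and a mean value inequality}
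Our weight is a high convolution power of a short interval. Weights of this type occur as Ehrenpreis cutoffs in analysis. They also occur in log-free zero density estimates; see Weiss \cite[Lemma 3.2]{Weiss} and Thorner and Zaman \cite[Lemma 4.2]{TZ}. Given $\rho>0$, and $C_0,D$ as in (A), set
\begin{equation}\label{eqn:BH}
B=\frac{4e^{D+2}}{\rho},\qquad H=H(T)=\frac{\rho}{2}\log T .
\end{equation}

\begin{lem}\label{lem:weight}
For $T\ge3$, there is a probability density $\chi_T$ supported in $[0,2B]$ such that:
\begin{enumerate}[(i)]
\item If $\Im z\le C_0$ and $|z|\ge H$, then $|\widehat\chi_T(z)|\le e^{2BC_0}\,T^{-D-2}$.
\item If $g\in C_c^\infty(\R)$, then $g*\chi_T\to g(\,\cdot-B)$ uniformly as $T\to\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $k=\lceil\log T\rceil\le2\log T$ and $\beta=2B/k$. Let $\chi_T$ be the $k$-fold convolution of $\beta^{-1}\mathbf 1_{[0,\beta]}$. For $z$ as in (i),
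\[
|\widehat\chi_T(z)|=\Big|\frac{1-e^{-i\beta z}}{\beta z}\Big|^k
\le e^{2BC_0}\Big(\frac{k}{BH}\Big)^k
\le e^{2BC_0}e^{-(D+2)k},
\]
which gives (i). The density $\chi_T$ has mean $B$ and variance $B^2/(3k)$, which gives (ii).
\end{proof}

\begin{lem}\label{lem:meanvalue}
Let $S\subset\R$ be finite. For every $b\in L^2([T,T+H])$,
\[
\sum_{\gamma\in S}\Big|\frac1H\int_T^{T+H}b(\xi)e^{i\gamma\xi}\,d\xi\Big|^2
\le\big(1+O_S(H^{-1})\big)\,\frac1H\int_T^{T+H}|b(\xi)|^2\,d\xi .
\]
\end{lem}

\begin{proof}
The best constant is the norm of the Gram matrix of the functions $e^{-i\gamma\xi}$ with respect to $d\xi/H$. Its diagonal entries equal $1$, and its $(\gamma,\gamma')$ entry has modulus at most $2/(H|\gamma-\gamma'|)$ when $\gamma\ne\gamma'$.
\end{proof}

\section{Proof of Theorem \ref{thm:rigidity}}\label{sec:rigidity}

For a function $v:\R\to\CC$ with bounded support, define
\[
\mathcal{A}v(x)=\sum_{\ell\in\cL}a_\ell\,v(\ell-x).
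\]
This is a finite sum for each $x$. The theorem rests on two propositions. The first turns a shortage of resonances into a recurrence.

\begin{prop}\label{prop:l2}
Under the hypotheses of Theorem \ref{thm:rigidity}, there are an integer $K\ge1$ and a nonzero $\psi\in l^2([0,K])$ such that $\mathcal A\psi(x)=0$ for every $x>B$.
\end{prop}

The support of $\psi$ may be dense in $[0,K]$, so this recurrence has no immediate consequence for $\cL$. The second proposition, in which resonances play no part, removes this defect.

\begin{prop}\label{prop:finite}
Let $K\ge1$ be an integer, and suppose that a nonzero $\psi\in l^2([0,K])$ satisfies $\mathcal A\psi(x)=0$ for every $x>B$. Then there is a nonzero function $p$ with finite support such that $\mathcal Ap(x)=0$ for every $x>B$.
\end{prop}

\subsubsection*{Proof of Theorem \ref{thm:rigidity} from Propositions \ref{prop:l2} and \ref{prop:finite}}
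Let $p$ be the function that the two propositions provide. The support of $\mathcal Ap$ lies in $(\cL-\supp p)\cap(-\infty,B]$, which is finite. Part (i) now follows from the formal identity
\[
\Big(\sum_yp(y)e^{sy}\Big)\sum_{\ell\in\cL}a_\ell e^{-s\ell}=\sum_x\mathcal Ap(x)\,e^{-sx}.
\]

For (ii), write $\supp p=\{y_*,\,y_*-\omega_1,\dots,y_*-\omega_r\}$ with all $\omega_i>0$, and let $\cL_0=\{\ell\in\cL:\ell\le B+y_*\}$. If $\ell\in\cL\setminus\cL_0$, then the sum $\mathcal Ap(\ell-y_*)$ vanishes and contains the nonzero term $a_\ell\,p(y_*)$. It must contain a second nonzero term, so $\ell-\omega_i\in\cL$ for some $i$. After finitely many such steps, we reach $\cL_0$. \qed

\section{Annihilating the Resonances in a Disc}\label{sec:annihilate}

In this section, we prove Proposition \ref{prop:l2}. By \eqref{eqn:few} and \eqref{eqn:BH}, there are $\kappa>0$ and a sequence of values $T\to\infty$ for which
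\[
n(T,2H)\le\kappa H.
\]
All limits in $T$ are taken along this sequence or a subsequence of it. Fix an integer $K>2\pi\kappa$.

\subsection{The test functions}

\begin{lem}\label{lem:test}
For each such $T$, there are functions $f_\xi=f_{T,\xi}\in L^2([0,K])$, indexed by $\xi\in\R$ and jointly continuous on $\R\times[0,K]$, such that:
\begin{enumerate}[(i)]
\item $\|f_\xi\|_{L^2}^2\le K$, and hence $\|f_\xi\|_{L^1}\le K$.
\item $\widehat{f_\xi}(\lambda-\xi)=0$ for every resonance $\lambda$ with $|\lambda-T|\le2H$.
\item $\displaystyle\frac1H\int_T^{T+H}\int_0^Kf_\xi(y)\,dy\,d\xi\ge K-2\pi\kappa$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $W\subset L^2([0,K])$ be the span of the functions $e^{i\bar\lambda y}$, where $\lambda$ runs over the resonances with $|\lambda-T|\le2H$. Every $f\perp W$ satisfies $\widehat f(\lambda)=0$ at these resonances. Let $v_1,\dots,v_m$ be an orthonormal basis of $W$, so that $m\le\kappa H$. Put $e_\xi(y)=e^{i\xi y}$ on $[0,K]$, let $u_\xi$ be the orthogonal projection of $e_\xi$ onto $W^\perp$, and define
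\[
f_\xi(y)=e^{-i\xi y}u_\xi(y).
\]
Then (i) is clear, and (ii) holds because $\widehat{f_\xi}(\lambda-\xi)=\widehat{u_\xi}(\lambda)$. Moreover,
\[
\int_0^Kf_\xi(y)\,dy=\langle u_\xi,e_\xi\rangle=K-\sum_{j=1}^m|\widehat{v_j}(\xi)|^2 .
\]
By Plancherel's theorem, the last sum has integral $2\pi m\le2\pi\kappa H$ over $\R$. This proves (iii).
\end{proof}

\subsection{A short sum over lengths}

\begin{lem}\label{lem:short}
For every $g\in C_c^\infty(B,\infty)$,
\[
\lim_{T\to\infty}\ \sup_{T\le\xi\le T+H}\Big|\sum_{\ell\in\cL}a_\ell\,e^{i\xi\ell}\,(f_\xi*g)(\ell)\Big|=0 .
\]
\end{lem}

\begin{proof}
Let $g_0=g(\,\cdot+B)\in C_c^\infty(0,\infty)$ and $h=f_\xi*g_0*\chi_T$. The functions $h$ are smooth and are supported in one compact subset of $(0,\infty)$. Both $h$ and $h'$ are bounded uniformly in $T$ and $\xi$. We apply \eqref{eqn:trace} to $\phi(t)=e^{i\xi t}h(t)$, for which
\[
\widehat\phi(\lambda)=\widehat{f_\xi}(\lambda-\xi)\,\widehat{g_0}(\lambda-\xi)\,\widehat\chi_T(\lambda-\xi).
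\]

The resonances with $|\lambda-T|\le2H$ contribute nothing, by Lemma \ref{lem:test}(ii). All the others satisfy $|\lambda-\xi|\ge H$. In the half-plane $\Im z\le C_0$, we have $\widehat{f_\xi}(z)\ll1$, and integration by parts gives $\widehat{g_0}(z)\ll(1+|z|)^{-D-1}$. Since $1+|\lambda|\le(1+\xi)(1+|\lambda-\xi|)$, Lemma \ref{lem:weight}(i) and (A) yield
\[
\sum_{\lambda\in\cR}|\widehat\phi(\lambda)|
\ll T^{-D-2}(1+\xi)^{D+1}\sum_{\lambda\in\cR}(1+|\lambda|)^{-D-1}\ll T^{-1}.
\]

Next, $\int w(t)h(t)e^{i\xi t}\,dt\to0$ uniformly. For smooth $w$, this follows by integrating by parts, and the general case follows by approximating $w$ in $L^1$ on the common support. Therefore $\sum_\ell a_\ell e^{i\xi\ell}h(\ell)\to0$ uniformly in $\xi$. Finally,
\[
\|h-f_\xi*g\|_\infty\le K\,\|g_0*\chi_T-g\|_\infty\to0
\]
by Lemma \ref{lem:weight}(ii). Only a fixed finite set of lengths is involved, so we may replace $h$ by $f_\xi*g$.
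\end{proof}

\subsection{Proof of Proposition \ref{prop:l2}}
Let $\cG$ be the countable subgroup of $\R$ generated by $\cL$. For $\gamma\in\cG$, define
\[
F_{T,\gamma}(y)=\frac1H\int_T^{T+H}e^{i\gamma\xi}f_\xi(y)\,d\xi .
\]
These functions are bounded in $L^2([0,K])$. After passing to a diagonal subsequence, we may assume that $F_{T,\gamma}$ converges weakly to some $F_\gamma\in L^2([0,K])$ for every $\gamma\in\cG$.

Lemma \ref{lem:test}(iii) gives $\int F_0\ge K-2\pi\kappa>0$. Now let $S\subset\cG$ be finite. Applying Lemma \ref{lem:meanvalue} for each $y$ and integrating over $[0,K]$, we find that
\[
\sum_{\gamma\in S}\|F_{T,\gamma}\|_{L^2}^2\le\big(1+O_S(H^{-1})\big)K .
\]
We let $T\to\infty$, use the weak lower semicontinuity of the norm, and then exhaust $\cG$ by finite sets. This gives
\begin{equation}\label{eqn:mass}
0<\sum_{\gamma\in\cG}\|F_\gamma\|_{L^2}^2\le K .
\end{equation}

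Multiply the sum in Lemma \ref{lem:short} by $e^{i\gamma\xi}$, average over $T\le\xi\le T+H$, and let $T\to\infty$. We obtain
\[
\int g(x)\sum_{\ell\in\cL}a_\ell\,F_{\gamma+\ell}(\ell-x)\,dx=0
\]
for all $\gamma\in\cG$ and $g\in C_c^\infty(B,\infty)$. Fix representatives of the $F_\gamma$ that vanish outside $[0,K]$. Since $\cG$ is countable, there is a null set $E\subset\R$ such that
\begin{equation}\label{eqn:ae}
\sum_{\ell\in\cL}a_\ell\,F_{\gamma+\ell}(\ell-x)=0
\qquad\text{for all }\gamma\in\cG\text{ and all }x\in(B,\infty)\setminus E .
\end{equation}

For $\theta\in\R$, let $\psi_\theta$ vanish outside the coset $\theta+\cG$, and set
\[
\psi_\theta(\theta+\gamma)=F_\gamma(\theta+\gamma)\qquad(\gamma\in\cG).
\]
Then $\supp\psi_\theta\subset[0,K]$, and
\[
\int_\R\sum_y|\psi_\theta(y)|^2\,d\theta=\sum_{\gamma\in\cG}\|F_\gamma\|_{L^2}^2 .
\]
By \eqref{eqn:mass}, the function $\psi_\theta$ is a nonzero element of $l^2([0,K])$ for a set of $\theta$ of positive measure. Choose such a $\theta$ with $-\theta$ outside the null set $E+\cG$, and let $\psi=\psi_\theta$.

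Let $x>B$. If $-x\notin\theta+\cG$, then every term of $\mathcal A\psi(x)$ is zero. Otherwise, $-x=\theta+\gamma$ for some $\gamma\in\cG$. In that case $x\notin E$ and $\psi(\ell-x)=F_{\gamma+\ell}(\ell-x)$ for all $\ell\in\cL$, so $\mathcal A\psi(x)=0$ by \eqref{eqn:ae}. \qed

\section{Recurrences with Finitely Many Terms}\label{sec:finite}

In this section, we prove Proposition \ref{prop:finite}. We first solve the equation $\mathcal Ap=0$ on a bounded interval, and then we show that the solution works on the whole half-line. Let $I=[0,K+1)$.

\subsection{A solution on a bounded interval}

\begin{lem}\label{lem:local}
Under the hypotheses of Proposition \ref{prop:finite}, there is a nonzero function $p$ with finite support in $I$ such that $\mathcal Ap(x)=0$ for $B<x\le B+K$.
\end{lem}

\begin{proof}
Let
\[
V=\{v\in l^2(I):\mathcal Av(x)=0\text{ for }B<x\le B+K\}.
\]
Each of these equations involves finitely many values of $v$, so $V$ is closed. The equations involve only the lengths in the finite set $\cL_1=\{\ell\in\cL:\ell\le B+2K+1\}$.

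Let $\Pi$ be the orthogonal projection of $l^2(I)$ onto $V$, and let $\mathbf 1_y$ be the indicator function of a point $y$. Normalize $\psi$ to have norm $1$, choose $y_0\in\supp\psi$, and put $c=|\psi(y_0)|^2$. For $0\le u<1$, the translate $\psi(\,\cdot-u)$ is a unit vector in $V$. Consequently,
\begin{equation}\label{eqn:diagonal}
\langle\Pi\mathbf 1_y,\mathbf 1_y\rangle=\|\Pi\mathbf 1_y\|^2\ge c
\qquad\text{for all }y\in[y_0,y_0+1)\subset I .
\end{equation}

For an integer $N\ge0$, define
\[
\Phi_N=\Z+\Big\{\sum_{\ell\in\cL_1}k_\ell\,\ell:\ k_\ell\in\Z,\ \sum_{\ell\in\cL_1}|k_\ell|\le2N\Big\}.
\]
These sets increase with $N$ and have period $1$. The number $\varphi_N$ of points of $\Phi_N$ in a period satisfies $1\le\varphi_N\le(4N+1)^{\#\cL_1}$. Thus $\varphi_N$ does not grow exponentially, and we may fix $N$ such that
\[
(K+1)(\varphi_{N+1}-\varphi_N)<c\,\varphi_N .
\]
Let $Y=\Phi_{N+1}\cap I$ and $Y'=\Phi_N\cap I$. Since $K$ is an integer, $\#(Y\setminus Y')<c\,\varphi_N$.

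The compression of $\Pi$ to the finite-dimensional space $l^2(Y)$ has its eigenvalues in $[0,1]$. By \eqref{eqn:diagonal}, its trace is at least $c\,\varphi_N$, and hence so is its rank. Its range consists of restrictions to $Y$ of elements of $V$. Therefore
\[
\dim\{v|_Y:v\in V\}\ge c\,\varphi_N>\#(Y\setminus Y').
\]
It follows that some $v\in V$ vanishes on $Y\setminus Y'$ but not on all of $Y$. Let $p$ equal $v$ on $Y$ and $0$ elsewhere. Then $p$ is nonzero and is supported in $Y'$.

Let $B<x\le B+K$. If every term of $\mathcal Ap(x)$ vanishes, there is nothing to prove. Otherwise, $\ell-x\in\Phi_N$ for some $\ell\in\cL_1$. Then $\ell'-x\in\Phi_{N+1}$ for every $\ell'\in\cL_1$. The functions $p$ and $v$ agree on $\Phi_{N+1}$, so $\mathcal Ap(x)=\mathcal Av(x)=0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:finite}}
Take $p$ from Lemma \ref{lem:local} and let $\nu=\mathcal Ap$. The support of $\nu$ has finitely many points in each bounded interval. Since $\supp p\subset[0,\infty)$, we have
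\begin{equation}\label{eqn:commute}
\sum_x\nu(x)\,\psi(x-z)=\sum_yp(y)\,\mathcal A\psi(y+z)=0\qquad\text{for all }z>B,
\end{equation}
where all sums are finite.

Suppose that $\nu$ does not vanish on $(B,\infty)$, and let $x_1$ be the least point of its support there. By Lemma \ref{lem:local}, $x_1>B+K$. Choose $\eta>0$ such that $\nu$ vanishes on $(x_1,x_1+\eta)$. Then choose $y_1\in\supp\psi$ such that $\supp\psi\subset[0,y_1+\eta)$, and let $z=x_1-y_1>B$. A nonzero term on the left side of \eqref{eqn:commute} must have $z\le x<x_1+\eta$, which forces $x=x_1$. Hence that side equals $\nu(x_1)\psi(y_1)\ne0$, a contradiction. \qed

\section{Length Spectra: Proof of Theorem \ref{thm:main}}\label{sec:lengths}

The first limit in \eqref{eqn:main}, for all $\rho>0$, implies the second. Indeed, for large $T$, the region defining $N_\rho(T)$ contains $\gg T/\log T$ disjoint discs $|\lambda-t|\le\frac\rho2\log t$ with $T/4\le t\le T/2$. By Lemma \ref{lem:trace}, it therefore suffices to show in each case that one of the conclusions of Theorem \ref{thm:rigidity} fails.

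\subsection{Hyperbolic manifolds}
Case (a) follows from the next lemma, which is incompatible with Theorem \ref{thm:rigidity}(ii).

\begin{lem}\label{lem:hyperbolic}
Let $\Gamma$ be a non-elementary, torsion-free, discrete group of isometries of $\mathbb H^d$. There is $c>0$ such that, for all large $x$, the closed geodesics of $\Gamma\backslash\mathbb H^d$ have at least $e^{cx}$ distinct lengths in $(0,x]$.
\end{lem}

\begin{proof}
We use the hyperboloid model, in which $\Gamma$ acts linearly on $\R^{d+1}$ and preserves the form $q(v)=v_1^2+\dots+v_d^2-v_{d+1}^2$. Let $\ell(\gamma)\ge0$ be the translation length of $\gamma\in\Gamma$. It is either zero or the length of a closed geodesic. The eigenvalues of $\gamma$ are $e^{\pm\ell(\gamma)}$ and $d-1$ numbers of modulus one, so
\begin{equation}\label{eqn:tracelength}
|\tr\gamma-e^{\ell(\gamma)}|\le d .
\end{equation}

If $U\subset\R^{d+1}$ is an invariant subspace, then $U\cap U^\perp=0$. Otherwise this intersection would be an invariant null line, and a non-elementary discrete group fixes no point at infinity. Hence the action is completely reducible. Let $\mathfrak A$ be the real matrix algebra spanned by $\Gamma$. The set
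\[
\{a\in\mathfrak A:\tr(ba)=0\text{ for all }b\in\mathfrak A\}
\]
is an ideal. Its elements are nilpotent, because all their powers have trace zero. Such an ideal annihilates every irreducible module, so by complete reducibility it is zero. Thus, if $\beta_1,\dots,\beta_k\in\Gamma$ form a basis of $\mathfrak A$, then
\begin{equation}\label{eqn:norm}
\|a\|\ll\max_i|\tr(\beta_ia)|\qquad\text{for all }a\in\mathfrak A .
\end{equation}

Fix $o\in\mathbb H^d$, and attach to each $\gamma\in\Gamma$ the tuple $(\ell(\beta_1\gamma),\dots,\ell(\beta_k\gamma))$. If $\gamma$ and $\gamma'$ have the same tuple, then $\|\gamma-\gamma'\|\ll1$ by \eqref{eqn:tracelength} and \eqref{eqn:norm}. It follows that
\[
2\cosh\dist(\gamma o,\gamma'o)-2=q(\gamma o-\gamma'o)\ll1 .
\]
By discreteness, each tuple arises from $O(1)$ elements of $\Gamma$. Since $\Gamma$ contains a free group of rank two, exponentially many $\gamma$ satisfy $\dist(o,\gamma o)\le x$. For these elements, every entry of the tuple is at most $x+O(1)$. Taking $k$-th roots proves the lemma.
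\end{proof}

\subsection{Convex obstacles}
Here we use one explicit family of rays. Let $i_0=3$, and for $j\ge1$ let $i_j$ be $1$ or $2$ according as $j$ is odd or even. For $m\ge2$, define
\[
L_m=\min\Big\{\sum_{j=0}^{m-1}|x_{j+1}-x_j|:\ x_j\in\cO_{i_j}\text{ for }0\le j\le m\Big\}.
\]
Let $L=\dist(\cO_1,\cO_2)$.

\begin{lem}\label{lem:obstacles}
The number $2L_m$ is the length of a periodic ray with $2m$ reflections. Moreover, there are constants $A>\alpha>0$ such that, for all large $m$,
\[
e^{-Am}\le L_{m+1}-L_m-L\le e^{-\alpha m}.
\]
\end{lem}

\begin{proof}
Let $x_0,\dots,x_m$ attain the minimum $L_m$. For $0<j<m$, the body $\cO_{i_j}$ misses the segment $[x_{j-1},x_{j+1}]$. Hence the function $x\mapsto|x-x_{j-1}|+|x-x_{j+1}|$ has nonzero gradient on $\cO_{i_j}$. By minimality, $x_j$ lies on the boundary, and the unit vectors from $x_j$ towards $x_{j-1}$ and $x_{j+1}$ add up to a positive multiple of the outer normal. This is the law of reflection. In the same way, the first and last segments are normal to the boundary at $x_0$ and $x_m$. No segment meets a third body. Traversing the path forwards and then backwards gives the required periodic ray.

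Let $q_1\in\cO_1$ and $q_2\in\cO_2$ be the points at distance $L$. There are constants $c,C>0$ such that, for $x\in\partial\cO_1$ and $y\in\partial\cO_2$,
\begin{equation}\label{eqn:quadratic}
c\big(|x-q_1|^2+|y-q_2|^2\big)\le|x-y|-L\le C\big(|x-q_1|^2+|y-q_2|^2\big).
\end{equation}
The upper bound holds because $(q_1,q_2)$ minimizes a smooth function on $\partial\cO_1\times\partial\cO_2$. For the lower bound, let $e=(q_2-q_1)/L$. Then
\[
|x-y|-L\ge\langle q_1-x,e\rangle+\langle y-q_2,e\rangle,
\]
and by positive curvature these two terms are $\gg|x-q_1|^2$ and $\gg|y-q_2|^2$, respectively.

For $1\le j\le m$, put $r_j=|x_j-q_{i_j}|$ and $S_j=r_j^2+\dots+r_m^2$. Replacing each $x_k$ with $k>j$ by $q_{i_k}$ cannot shorten the path. By \eqref{eqn:quadratic}, this gives
\[
c\,S_{j+1}\le C\,r_j^2=C(S_j-S_{j+1})\qquad(1\le j<m).
\]
Thus $S_2\ll1$ and $S_{j+1}\le\vartheta S_j$, where $\vartheta=C/(C+c)<1$. In particular, $r_m^2\ll\vartheta^m$. Appending the point $q_{i_{m+1}}$ to the path, we obtain $L_{m+1}\le L_m+L+Cr_m^2$. This proves the upper bound.

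For the lower bound, let $x_0,\dots,x_{m+1}$ instead attain $L_{m+1}$. Define $r_j$ as before, and put $\sigma_j=r_j+r_{j+1}$ for $1\le j\le m$. Deleting the last segment and using \eqref{eqn:quadratic}, we get
\[
L_{m+1}\ge L_m+L+\tfrac c2\,\sigma_m^2 .
\]
The billiard map is smooth near the orbit that bounces between $q_1$ and $q_2$. Hence there are constants $\eta>0$ and $C_1\ge1$, independent of $m$, with the following property. If $\sigma_j\le\eta$, then the ray that comes from $x_{j+1}$ and reflects at $x_j$ next hits $\cO_{i_{j+1}}$; in particular $j\ge2$, because $x_0\in\cO_3$; and $\sigma_{j-1}\le C_1\sigma_j$. Therefore $\sigma_1>\eta$, and $\sigma_j\ge\min\{\eta,\sigma_{j-1}/C_1\}$ for $j\ge2$. We conclude that $\sigma_m\ge\eta\,C_1^{-m}$, which proves the lower bound.
\end{proof}

We can now treat case (b). By Lemmas \ref{lem:trace}(b) and \ref{lem:obstacles}, we have $2L_m\in\cL$ for all large $m$. For the Neumann problem, this is because all the amplitudes are positive. For the Dirichlet problem, $L_m\to\infty$, so our hypothesis implies that for large $m$ every ray of length $2L_m$ has an even number of reflections.

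Suppose that the conclusion of Theorem \ref{thm:rigidity}(ii) holds. The subgroup of $\R$ generated by $\cL_0$, the $\omega_i$, and $2L$ is free of some finite rank $k$. Fix a basis for it. Each $\ell\in\cL$ has coordinates of size $O(1+\ell)$ in this basis. Since $L_m\ll m$, the number
\[
\epsilon_m=2L_{m+1}-2L_m-2L
\]
has coordinates of size $O(m)$.

Fix an integer $b\ge2A/\alpha$. Let $M$ be a large integer, and put $m_j=b^jM$ for $0\le j\le k$. Any $k+1$ vectors in $\Z^k$ are linearly dependent, so Cramer's rule gives integers $n_j\ll M^k$, not all zero, such that
\[
n_0\epsilon_{m_0}+\dots+n_k\epsilon_{m_k}=0 .
\]
Let $j$ be the least index with $n_j\ne0$. By Lemma \ref{lem:obstacles},
\[
e^{-Am_j}\le|n_j|\,\epsilon_{m_j}\le\sum_{i>j}|n_i|\,\epsilon_{m_i}\ll M^ke^{-\alpha bm_j}\le M^ke^{-2Am_j}.
\]
Since $m_j\ge M$, this is impossible for large $M$. Case (b) follows.

\subsection{Contact Anosov flows}
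In case (c), $\lambda=0$ is a resonance. There is also an $\eta>0$ such that only finitely many resonances satisfy $\Im\lambda>-\eta$; see Tsujii \cite{Tsujii} and Nonnenmacher and Zworski \cite{NZ}. Let $F(s)$ be the meromorphic continuation of $\sum_\ell a_\ell e^{-s\ell}$. By Lemma \ref{lem:trace}(c), $F$ has a pole with nonzero residue at $s=0$, and it has only finitely many poles in $\Re s>-\eta$.

Suppose that the conclusion of Theorem \ref{thm:rigidity}(i) holds. Then $F=Q/P$ for large $\Re s$, and hence on $\CC$. Choose $0<r<\eta$ such that $P(s)\ne0$ for $0<|s|\le r$. By Dirichlet's approximation theorem, there is a sequence $\tau_j\to\infty$ such that $e^{-i\tau_jx}\to1$ for each of the finitely many exponents $x$ of $P$ and $Q$. Then $F(s+i\tau_j)\to F(s)$ uniformly on $|s|=r$, and so
\[
\oint_{|s|=r}F(s+i\tau_j)\,ds\longrightarrow\oint_{|s|=r}F(s)\,ds\ne0 .
\]
Thus $F$ has a pole within distance $r$ of $i\tau_j$ for every large $j$. This gives infinitely many poles in $\Re s>-\eta$, a contradiction. The proof of Theorem \ref{thm:main} is complete. \qed

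\end{document}
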